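\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\grad}{\nabla}
\newcommand{\laplace}{\Delta}
\renewcommand{\div}{\grad\cdot}
\newcommand{\R}{\mathbf{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Finite-time rupture in the thin film equation for all mobility exponents below two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth positive solutions of the thin film equation $\partial_tu+\div(u^n\grad\laplace u)=0$ can reach zero in finite time for every $0<n<2$, in one and in two dimensions and without external forcing. This includes the equation with linear mobility, a member of the fourth-order family studied by McCann and Seis \cite{McCannSeis} and the lubrication model for a neck in a Hele--Shaw cell, for which finite-time pinch-off was predicted numerically in the 1990s. Rupture was previously known for $n<1$. Our solutions touch down with a parabolic profile, at a discrete family of rates. They are found by shooting, and are controlled by one energy estimate for a time derivative of high order.
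\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper concerns the loss of positivity in the thin film equation
\begin{equation}\label{tfe}
\partial_tu+\div\left(u^n\grad\laplace u\right)\;=\;0 .
\end{equation}
The unknown is the height of a viscous film on a substrate of dimension $N=1$ or $N=2$, and the mobility exponent $n>0$ encodes the friction law. For $n=N=1$, the equation describes a thin neck of fluid in a Hele--Shaw cell \cite{CDGKSZ,GiacomelliOtto}. We work on the unit ball $\Omega\subset\R^N$ with the usual conditions
\begin{equation}\label{bc}
\grad u\cdot\nu\;=\;\grad\laplace u\cdot\nu\;=\;0\quad\mbox{on }\partial\Omega,
\end{equation}
under which mass is conserved and the energy $\frac12\int|\grad u|^2dx$ decreases. Smooth positive data produce a smooth positive solution for a short time. We say that it {\em ruptures} if its minimum tends to zero in finite time.

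\medskip

For $n=1$, equation \eqref{tfe} is the member $m=3/2$ of the family
\[
\partial_tu+\div\left(u\grad\left(u^{m-3/2}\laplace u^{m-1/2}\right)\right)\;=\;0,
\]
which is tied to the porous medium equation by its gradient flow structure. This link yields the convergence to self-similarity \cite{CarrilloToscani,MMS}, and {\sc McCann \& Seis} \cite{McCannSeis} used it to diagonalize the linearized dynamics. Near the self-similar solution, {\sc Seis} \cite{Seis} and {\sc Seis \& Winkler} \cite{SeisWinkler} then obtained a smooth nonlinear theory parallel to that of the porous medium equation. Away from this regime one meets the obstacle emphasized in \cite{McCannSeis}: there is no comparison principle. The most basic consequence of that principle for the porous medium equation is that positive solutions stay positive, and hence smooth. We show that the analogy fails at this point.

\medskip

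For which $n$ rupture can occur is an old question, see the survey \cite{BertozziNotices}. In one dimension, {\sc Bernis \& Friedman} \cite{BernisFriedman} excluded it for $n\ge4$, and {\sc Bertozzi, Brenner, Dupont \& Kadanoff} \cite{BBDK} for $n\ge7/2$. The recent preprint \cite{Pos} lowers this bound to $87/38$. In the other direction, loss of positivity for $n<1/2$ goes back to {\sc Beretta, Bertsch \& Dal Passo} \cite{BBDP}, and finite-time rupture for $0<n<1$ was recently obtained in \cite{Rup}. This is the closest earlier result.

\medskip

The Hele--Shaw case $n=1$ has received particular attention, because rupture there means the breakup of a drop. Simulations and matched asymptotics by {\sc Dupont, Goldstein, Kadanoff \& Zhou} \cite{DGKZ} and by {\sc Almgren, Bertozzi \& Brenner} \cite{ABB} indicate that it can happen in finite time. {\sc Constantin, Elgindi, Nguyen \& Vicol} \cite{CENV} proved that a sufficiently large pressure at the boundary forces pinch-off in finite {\em or infinite} time. To our knowledge, finite-time rupture has not been proved for any $n\ge1$.

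\medskip

In the present work we construct rupturing solutions for all $0<n<2$, see Theorem \ref{T1}. Together with \cite{Pos}, this places the exponent beyond which one-dimensional films always stay positive between $2$ and $87/38\approx2.29$. The main idea is to make the minimum of $u$ vanish to very high order in time. The neck then relaxes much faster than it shrinks, and a time derivative of $u$ of high order obeys an energy estimate up to the time of rupture. Everything else is recovered from this derivative by integrating ordinary differential equations in space.

\medskip

Several ingredients have a history. Parabolic necks with a flux that is linear in $x$ appear in the formal analysis of \cite{BBDK,BertozziSym,ABB}. That the linearization around a singular steady state selects a discrete family of rates, which can then be realized by a topological argument in the manner of {\sc Wa\.zewski} \cite{Wazewski}, is familiar from the work of {\sc Herrero \& Vel\'azquez} \cite{HV} on semilinear heat equations. Estimating time derivatives first and recovering spatial regularity from the equation is a common device for degenerate problems, see for instance {\sc Coutand \& Shkoller} \cite{CS}.

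\medskip

Our solutions are obtained by tuning finitely many parameters, and we do not claim that they are stable or that they are the ones seen in simulations. We also make no claim for $n\ge2$, or for the members $m\ne3/2$ of the above family.

\medskip

The paper is arranged as follows. Subsection \ref{S:neck} introduces the variables for the neck, and Subsection \ref{S:lin} explains formally where the rates come from. Section 2 contains the rigorous analysis. We state the result in Subsection \ref{S:main}, fix parameters in Subsection \ref{S:par}, and study the neck at a fixed time in Subsection \ref{S:static}. Initial data are built in Subsection \ref{S:data}, the energy estimate is derived in Subsection \ref{S:energy}, and the proof is completed in Subsection \ref{S:proof}. An appendix treats the borderline case $N=1$, $n=3/2$.

\subsection{The neck}\label{S:neck}

All functions in this paper are radial in $x$, that is, even if $N=1$. We write $r=|x|$, use a prime for $\partial_r$ and a dot for $\partial_t$, and set
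\[
\K v(r)=r^{1-N}\int_0^rs^{N-1}v(s)\,ds,\qquad d=4-2n>0 .
\]
Every paraboloid $\eps+r^2$ is a stationary solution of \eqref{tfe}. Given a smooth positive solution $u$, we therefore define
\begin{equation}\label{dec}
\eps(t)=u(t,0),\qquad\delta=\sqrt\eps,\qquad\rho=\sqrt{\delta^2+r^2},\qquad\vp=u-\rho^2,\qquad\chi=\laplace\vp .
\end{equation}
Thus $\delta$ is the width of the neck. Integrating \eqref{tfe} from the origin gives
\begin{equation}\label{ode}
\chi'\;=\;(\laplace u)'\;=\;-u^{-n}\K\dot u,\qquad\vp'=\K\chi,\qquad\vp(t,0)=0 .
\end{equation}
The neck relaxes on the time scale $\delta^4/\eps^n=\delta^d$. Let $\tau$ be the time that remains until rupture. If $\tau\approx\delta^\beta$ with $\beta\ll d$, then $\vp$ should be a small correction. This is where the condition $n<2$ enters.

\subsection{Linearization}\label{S:lin}

The linearization of \eqref{tfe} around the degenerate paraboloid $r^2$ is
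\[
\partial_tw+\div\left(r^{2n}\grad\laplace w\right)\;=\;0 .
\]
The spatial operator lowers the degree of homogeneity by $d$. Every polynomial $\eps(t)$ thus generates a terminating solution $w=\eps+c_1\dot\eps r^d+c_2\ddot\eps r^{2d}+\dots$, with logarithms for resonant $d$. These solutions play the role that the polynomial eigenfunctions play in \cite{McCannSeis}. Their dissipation $\int r^{2n}|\grad\laplace w|^2dx$ is finite near the origin precisely if $d+N>2$. In that case we expect $\eps$ to behave like a smooth function of time, which can be tuned to vanish like $\tau^k$ for an integer $k$.

\medskip

If $N=1$ and $d<1$, a different family is selected. By \eqref{ode}, the slope of $\vp$ just outside the neck is approximately $\dot\eps\int r^2u^{-n}dr\approx\dot\eps\,\delta^{3-2n}$. The relevant solutions now have the form $w=b(t)r+c_1\dot br^{1+d}+\dots$, and it is the slope $b$ that should be smooth in time. If it vanishes like $\tau^{k-1}$, then $\delta^{5-2n}\approx\tau^k$.

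\medskip

These heuristics motivate the following definitions, in which $R$ is a small fixed radius. We distinguish two cases.
\begin{itemize}
\item[(A)] $N=2$, or $N=1$ and $n<3/2$. We set $q=0$ and
\[
I=1,\qquad W=\dot u(t,R),\qquad Z=\dot\vp(t,R).
\]
\item[(B)] $N=1$ and $3/2<n<2$. We set $q=2n-3=1-d\in(0,1)$ and
\[
I=\int_0^Rr^2u^{-n}\,dr,\qquad W=(u'-ru'')(t,R),\qquad Z=\int_0^Rru^{-n}\K\dot\vp\,dr .
\]
\end{itemize}
In both cases we have the exact identity
\begin{equation}\label{Y}
Y\;:=\;\dot\eps I\;=\;W-Z .
\end{equation}
This is obvious in case (A). In case (B) it follows from $W=-\int_0^Rru'''dr$ and \eqref{ode}. We will construct solutions with $Y\approx-\tau^{k-1}$.

\section{Rigorous construction}

We use the following standard facts on uniformly parabolic problems, which rest on the linear theory of \cite{Eidelman,Solonnikov}; see also \cite{BernisFriedman}. Let $\bar u\in C^\infty(\bar\Omega)$ be positive and constant near $\partial\Omega$, so that all compatibility conditions hold. Then \eqref{tfe}, \eqref{bc} has a unique maximal positive solution with initial datum $\bar u$, smooth up to the initial time and the boundary. It is radial if $\bar u$ is. On compact subintervals of its interval of existence it depends continuously on $\bar u$ in the $C^\infty$ topology. Finally, it can be continued as long as $u$, $1/u$, $\dot u$, $\grad u$ and $\grad\laplace u$ remain bounded.

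\subsection{Main result}\label{S:main}

\begin{theorem}\label{T1}
Let $N\in\{1,2\}$ and $0<n<2$. Let $k\ge k_0(n,N)$ be an integer, and set
\[
\alpha=\left\{\begin{array}{ll}k&\mbox{if $N=2$ or $n\le3/2$},\\[0.3em] \dfrac{2k}{5-2n}&\mbox{if $N=1$ and $n>3/2$}.\end{array}\right.
\]
Let $f\in C^\infty(\bar\Omega)$ be radial and constant near $\partial\Omega$, with $f(0)=0$ and $f>0$ elsewhere, and let $\eta>0$. Then there are $T\in(0,\eta)$ and a strictly positive radial solution $u\in C^\infty([0,T)\times\bar\Omega)$ of \eqref{tfe}, \eqref{bc} with $\|u(0)-f\|_{C^1}<\eta$ that ruptures at time $T$. More precisely, the following holds as $t\uparrow T$.
\begin{itemize}
\item[(i)] If $(N,n)\ne(1,3/2)$, then $u(t,0)/(T-t)^\alpha$ converges to a positive constant. In the remaining case, $u(t,0)=(T-t)^{\alpha+o(1)}$.
\item[(ii)] The solution converges in $C^2(\bar\Omega)$ to a function that vanishes only at the origin. For some $b>0$ and with $\delta=u(t,0)^{1/2}$, we have $\delta^{-2}u(t,\delta\xi)\to1+b|\xi|^2$ locally uniformly in $\xi$.
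\end{itemize}
\end{theorem}

For $n\ge1$ the solution also loses its smoothness, because $\frac d{dt}\log\eps=-\eps^{n-1}\laplace^2u(t,0)$ forces $\laplace^2u(t,0)$ to be unbounded. The one-dimensional solutions extend by reflection to periodic solutions on $\R$. Viewed as functions of $x_1$, they are rupturing periodic solutions in every dimension. For $N=2$, points have zero capacity, so the admissible $f$ are dense among all nonnegative radial functions in $H^1(\Omega)$. In particular, a flat two-dimensional film can be made to rupture by a perturbation of arbitrarily small $H^1$ norm. The boundary conditions of \cite{CDGKSZ,CENV} are discussed at the end of Subsection \ref{S:proof}.

\subsection{Parameters and coordinates}\label{S:par}

Until the appendix we assume (A) or (B). We shift time so that solutions start at $t=-T$, and we put $\tau=-t$. Let
\[
j=k-1,\qquad\beta=\frac{2-q}k .
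\]
We take $k$ so large that $\beta<1$, $2\beta\le d$, and
\begin{equation}\label{beta}
4\beta<d+N-2\quad\mbox{in case (A)},\qquad\frac q2+2\beta\le\min\Big\{\frac12,\,q-\beta\Big\}\quad\mbox{in case (B)}.
\end{equation}
The equation will be differentiated $J$ times in $t$, where the integer $J$ is defined by
\begin{equation}\label{J}
J=k+1\quad\mbox{in case (A)},\qquad\frac q2+\beta<2-J\beta\le\frac q2+2\beta\quad\mbox{in case (B)}.
\end{equation}
Since $2-k\beta=q$, we have $J\ge k+1$ in both cases, and $2-a\beta\ge0$ for all $a<J$.

\medskip

The radius $R\le1/4$ will be chosen first and the time $T$ last. Constants hidden in $\lesssim$ and $\sim$ depend only on $n$, $N$ and $k$. Constants denoted by $C$ may also depend on $R$ and $f$, but not on $T$.

\medskip

For a function $F$ of time we write $F_a=\partial_t^aF$. The Leibniz and chain rules express $(FG)_a$ and $(F^s)_a$ through $F_0,\dots,F_a$ and $G_0,\dots,G_a$. We use the same formulas, together with $(\dot F)_a=F_{a+1}$, for arbitrary finite sequences $(F_a)$. Notice that $(u^s)_a/u_0^s$ is a linear combination of products of quotients $u_b/u_0$ whose indices add up to $a$. Hence, if $|u_0-\rho^2|\le\rho^2/2$ and $|u_b|\lesssim\rho^{2-b\beta}$ for $1\le b\le a$, then
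\begin{equation}\label{chain}
|(u^{\pm n})_a|\;\lesssim\;\rho^{\pm2n-a\beta}.
\end{equation}

We now introduce the coordinates for the shooting argument. Given $\tau$, $\delta$ and $Y_0,\dots,Y_{j-1}$, let $e_a=Y_a+\partial_t^a(\tau^j)$ and
\begin{equation}\label{y}
y_a=6\tau^{a-j}\sum_{i=a}^{j-1}\frac{e_i\tau^{i-a}}{(i-a)!}\quad(0\le a<j),\qquad y_j=\frac{\delta^{2-q}}{\tau^k}.
\end{equation}
For fixed $\tau$ this change of variables is invertible, with
\[
e_a=\frac{\tau^{j-a}}6\sum_{i=a}^{j-1}\frac{(-1)^{i-a}y_i}{(i-a)!}.
\]
There is a constant $c_0=c_0(n)\in(0,1)$ such that
\begin{equation}\label{c0}
c_0\le\frac{1-q/2}{\delta^qI}\le\frac1{c_0}\qquad\mbox{whenever $\delta\le R$ and $|u-\rho^2|\le\rho^2/2$ on $[0,R]$}.
\end{equation}
We define the box
\[
Q=[-1,1]^j\times\Big[\frac{c_0}{4k},\frac2{kc_0}\Big].
\]
If $y\in Q$, then $|e_a|\le\tau^{j-a}/2$ and $\tau\sim\delta^\beta$. In particular, there is a constant $\Lambda\ge j!+1$ depending only on $n$, $N$, $k$ such that
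\begin{equation}\label{inQ}
-\tfrac32\tau^j\le Y_0\le-\tfrac12\tau^j\qquad\mbox{and}\qquad|Y_a|\le\Lambda\delta^{(j-a)\beta}\quad(0\le a<j).
\end{equation}

\subsection{The neck at a fixed time}\label{S:static}

We regard the time derivatives of \eqref{ode} and \eqref{Y} as a fixed point problem on an interval $[0,R']$, where $R'=R$ or $R'=2R$. Let $\A=\{j\}$ in case (A) and $\A=\{j,\dots,J-1\}$ in case (B). {\em Admissible data} consist of real numbers $\delta$, $Y_a$, $W_a$, $\gamma_a$ and a continuous function $\vp_J$ with
\begin{equation}\label{adm}
\begin{gathered}
0<\delta\le R,\qquad|Y_a|\le\Lambda\delta^{(j-a)\beta}\ \ (0\le a<j),\qquad|W_a|\le\Lambda\ \ (a\in\A),\\
|\gamma_a|\le R\ \ (0\le a<J),\qquad|\K\vp_J|\le\rho^{3-J\beta}\ \mbox{ on }[0,R'].
\end{gathered}
\end{equation}
The unknown is a vector $\Phi=(\vp_0,\dots,\vp_{J-1})$ of continuous functions on $[0,R']$. We allow complex values and use the norm
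\begin{equation}\label{norm}
\|\Phi\|=\max\left\{2\sup\frac{|\vp_0|}{\rho^2},\ \max_{1\le a<J}\sup\frac{|\vp_a|}{\rho^{2-a\beta+\beta/4}}\right\}.
\end{equation}
Given $\Phi$ with $\|\Phi\|\le1$, we put $u_0=\rho^2+\vp_0$ and $u_a=\eps_a+\vp_a$ for $1\le a\le J$. The numbers $\eps_a$ are determined by
\begin{equation}\label{rec}
(\dot\eps I)_a=Y_a\quad(0\le a<j),\qquad(\dot\eps I)_a=W_a-Z_a\quad(a\in\A),
\end{equation}
supplemented by $\eps_J=0$ in case (A). Here $I_a$ and $Z_a$ are computed from the formulas of Subsection \ref{S:lin}. They involve $\eps_b$ only for $b\le a$, so \eqref{rec} determines $\eps_{a+1}$ recursively, provided that $I_0\ne0$. Finally, for $0\le a<J$ we define
\begin{equation}\label{map}
P_a=-\left(u^{-n}\K\dot u\right)_a,\qquad\chi_a(r)=\gamma_a-\int_r^RP_a\,ds,\qquad(\T\Phi)_a(r)=\int_0^r\K\chi_a\,ds .
\end{equation}

\begin{prop}\label{P1}
For admissible data and $\|\Phi\|\le1$, the vector $\T\Phi$ is well defined, and
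\begin{equation}\label{est1}
|\eps_a|\lesssim\delta^{2-a\beta}\ \ (a\le J),\qquad|u_a|\lesssim\rho^{2-a\beta},\quad|P_a|\lesssim\rho^{d-1-(a+1)\beta}\ \ (a<J).
\end{equation}
Moreover,
\begin{equation}\label{est2}
|Z_j|+\|\T\Phi\|\;\lesssim\;R^{\beta/4}.
\end{equation}
\end{prop}

\begin{proof}
Note that $\rho\le1$ on $[0,R']$.

\medskip

{\em Step 1. The numbers $\eps_a$.} In case (A) we have $k\beta=2$, so that $|\eps_{a+1}|=|Y_a|\lesssim\delta^{2-(a+1)\beta}$ for $a<j$. Also $|Z_j|=|\vp_k(R)|\lesssim R^{\beta/4}$, and hence $|\eps_k|\lesssim1$.

In case (B), the bound $|\vp_0|\le\rho^2/2$ gives $|\arg u_0|\le\pi/6$. Thus $\mathrm{Re}\,u_0^{-n}\gtrsim\rho^{-2n}$ and $|I_0|\gtrsim\delta^{-q}$. Let $a<J$ and suppose that $|\eps_b|\lesssim\delta^{2-b\beta}$ for $b\le a$. Then $|u_b|\lesssim\rho^{2-b\beta}$ for these $b$, and \eqref{chain} gives
\[
|I_b|\lesssim\int_0^\infty r^2\rho^{-2n-b\beta}\,dr\lesssim\delta^{-q-b\beta}\qquad(b\le a).
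\]
Since $|\K\vp_b|\lesssim\rho^{3-b\beta}$ for $1\le b\le J$, the integrand of $Z_a$ is bounded by a multiple of $\rho^{d-(a+1)\beta}=\rho^{-1+(j-a)\beta}$. For $a>j$ this yields $|Z_a|\lesssim\delta^{(j-a)\beta}$. For $a=j$, every term contains a factor $\K\vp_b$ with $1\le b\le k<J$. By \eqref{norm}, the integrand is then even bounded by a multiple of $\rho^{-1+\beta/4}$, and so $|Z_j|\lesssim R^{\beta/4}$. In all cases the right-hand side of \eqref{rec} is $\lesssim\delta^{(j-a)\beta}=\delta^{2-q-(a+1)\beta}$. The same bound holds for $\eps_{b+1}I_{a-b}$ with $b<a$. Dividing by $I_0$, we obtain $|\eps_{a+1}|\lesssim\delta^{2-(a+1)\beta}$, which closes the induction.

In both cases it follows that $|u_a|\lesssim\rho^{2-a\beta}$ for $a<J$ and $|\K u_a|\lesssim\rho^{3-a\beta}$ for $a\le J$. With \eqref{chain}, this proves \eqref{est1}.

\medskip

{\em Step 2. The three integrations.} As $d-\beta\ge\beta$, we have $|\chi_0|\lesssim R^\beta$, and thus $|(\T\Phi)_0'|\lesssim R^\beta r$ and $|(\T\Phi)_0|\lesssim R^\beta r^2$. For $1\le a<J$ let
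\[
\nu_a=\min\{d-(a+1)\beta,\,0\}-\beta/2 .
\]
Then $\beta/2-a\beta\le\nu_a<0$, because $d\ge2\beta$. From $|P_a|\lesssim\rho^{\nu_a-1}$ we get $|\chi_a|\lesssim\rho^{\nu_a}$. We claim that
\begin{equation}\label{slope}
|\K\chi_a|\lesssim\rho^{1+\nu_a}.
\end{equation}
This is immediate if $\nu_a>-N$. That inequality always holds in case (A), by \eqref{beta} and $J\beta=2+\beta$. In case (B) it holds for $a<j$, because $d-k\beta=-1$. If $a\ge j$ in case (B), then $\nu_a<-1$, and \eqref{rec} says that $-\int_0^RsP_a\,ds=W_a$. An integration by parts gives
\[
\K\chi_a(r)=r\chi_a(r)-\int_0^rsP_a\,ds=r\chi_a(r)+W_a+\int_r^RsP_a\,ds,
\]
and \eqref{slope} follows again. Finally $\nu_a\ge\beta/2-a\beta>-2$, so one more integration yields $|(\T\Phi)_a|\lesssim\rho^{2+\nu_a}\le\rho^{2-a\beta+\beta/2}$. This proves \eqref{est2}.
\end{proof}

From now on, $R$ is so small that \eqref{est2} implies
\begin{equation}\label{small}
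|Z_j|\le\tfrac1{24}\qquad\mbox{and}\qquad\|\T\Phi\|\le\tfrac18 .
\end{equation}

To a smooth positive solution $u$ we attach, at each time $t<0$, the vector $\Phi=(\partial_t^a\vp)_{a<J}$ on $[0,R]$, the point $y(t)$ given by \eqref{y}, and the data
\[
\delta,\qquad Y_a=\partial_t^aY,\qquad W_a=\partial_t^aW,\qquad\gamma_a=\partial_t^a\chi(t,R).
\]
In case (B) we put $\vp_J=\partial_t^J\vp$. In case (A) we do not split the top derivative and put $\vp_J=\partial_t^Ju$, in accordance with the convention $\eps_J=0$. If these data are admissible and $\|\Phi\|\le1$, then differentiating \eqref{ode} and \eqref{Y} shows that
\begin{equation}\label{fix}
u_a=\partial_t^au,\qquad P_a=(\laplace u_a)',\qquad\Phi=\T\Phi .
\end{equation}

\subsection{Initial data}\label{S:data}

Let $D=\{R/2\le|x|\le1\}$, and let $\kappa=\partial_t^j(-\tau^j)=(-1)^kj!$.

\begin{prop}\label{P2}
If $R$ and then $T$ are small enough, there is a continuous map $Q\ni y\mapsto\bar u^y\in C^\infty(\bar\Omega)$ with the following properties. Each $\bar u^y$ is radial, positive and constant near $\partial\Omega$, and $\|\bar u^y-f\|_{C^1}<\eta$. The solution with $u(-T)=\bar u^y$ satisfies, at time $t=-T$:
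\begin{itemize}
\item[(i)] $y(-T)=y$, $\|\Phi\|\le1/8$, $\gamma_a=0$ for $a<J$, $W_j=\kappa$, and $W_a=0$ for $a\in\A\setminus\{j\}$.
\item[(ii)] $u\ge1/C$ on $D$, and $\|u_a\|_{L^\infty(\Omega)}+\|u_a\|_{C^3(D)}\le C$ for $a\le J$.
\item[(iii)] The function $G:=u_J(-T)$ is constant on $\{r\le R\}$ and vanishes near $\partial\Omega$.
\end{itemize}
\end{prop}

\begin{proof}
Given $y\in Q$, we define $\delta$ and $Y_0,\dots,Y_{j-1}$ by \eqref{y} with $\tau=T$. We take $\gamma_a$ and $W_a$ as in (i), $\vp_J=0$ and $R'=2R$. By \eqref{inQ}, these data are admissible for small $T$. The map $\T$ is holomorphic on the open unit ball and bounded by $1/8$. By Cauchy's estimate it is a contraction, with constant $1/4$, on the ball of radius $1/2$. It preserves real vectors, so it has a real fixed point $\Phi$, and $\|\Phi\|\le1/8$. Both $\T$ and the weights in \eqref{norm} depend continuously on $y$, and hence so does $\Phi$.

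We have
\[
\K v(r)\frac xr=x\int_0^1s^{N-1}v(sx)\,ds .
\]
Thus \eqref{map} shows that if all $u_a$ are of class $C^\ell$ on the ball $\{r\le2R\}$, then they are of class $C^{\ell+2}$. They are therefore smooth, and depend continuously on $y$ in $C^\infty$. By \eqref{est1}, the functions $u_a$ with $a<J$ and the constant $u_J=\eps_J$ are bounded uniformly in $y$ and $T$. On $R/2\le r\le2R$ we have $u_0\ge R^2/8$, and differentiating \eqref{map} shows that all derivatives of the $u_a$ are bounded there, again uniformly.

Let $\zeta$ be a radial cut-off function with values in $[0,1]$, equal to $1$ for $r\le3R/2$, supported in $\{r<2R\}$, and such that $|\zeta'|\lesssim1/R$. We set
\[
\bar u^y=\zeta u_0+(1-\zeta)f .
\]
On $\{r\le2R\}$, both $u_0$ and $f$ are $O(R^2)$ and their gradients are $O(R)$. Hence $\|\bar u^y-f\|_{C^1}<\eta$ for small $R$.

The fixed point satisfies $(\laplace u_a)'=P_a$. Multiplying by $u^n$ in the sense of the Leibniz rule and taking the divergence, we find
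\[
u_{a+1}=-\div\left(u^n\grad\laplace u\right)_a\qquad(0\le a<J).
\]
The time derivatives of a solution are computed from its initial datum by the same local recursion. So they coincide with $u_0,\dots,u_J$ on $\{r<3R/2\}$, and they satisfy (ii) and (iii). Property (i) follows from \eqref{rec}, \eqref{map} and \eqref{Y}.
\end{proof}

\subsection{The energy estimate}\label{S:energy}

The radius $R$ is now fixed.

\begin{prop}\label{P3}
Let $T$ be small enough. Suppose that the solution starting from some $\bar u^y$ exists on $[-T,t_1]$, where $t_1<0$, and satisfies there
\begin{equation}\label{boot}
y(t)\in Q,\qquad\|\Phi\|\le1,\qquad\|u_J-G\|_{H^1(\Omega)}\le T^{1/4}.
\end{equation}
Then on this interval the data attached to $u$ are admissible, we have $u\ge1/C$ on $D$ and $\|u_a\|_{C^3(D)}\le C$ for $a<J$, and
\begin{equation}\label{better}
|Y_j-\kappa|\le\tfrac1{12},\qquad\|\Phi\|\le\tfrac18,\qquad\|u_J-G\|_{H^1(\Omega)}\le\tfrac12T^{1/4}.
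\end{equation}
\end{prop}

\begin{proof}
{\em Step 1. Away from the neck.} For radial functions, the $H^1$ norm controls the norm of $L^1(\Omega)\cap L^\infty(D)$. Hence $u_J$ is bounded by $C$ in this space. Integrating repeatedly in time, we see that $u_a(t)-u_a(-T)$ is bounded by $CT$ in the same space for $a<J$. On $D$ we thus have $u\ge1/C$, and $u_a$ and $\K u_a$ are bounded for $a\le J$. By \eqref{ode}, $(\laplace u_a)'$ is bounded on $D$ for $a<J$. This is an ordinary differential expression of third order, so $\|u_a\|_{C^3(D)}\le C$. By interpolation,
\[
\|u_a(t)-u_a(-T)\|_{C^2(D)}\le CT^{1/3}\qquad(a<J).
\]
For small $T$, it follows that $|\gamma_a|\le R$ for $a<J$ and $|W_a(t)-W_a(-T)|\le1/24$ for $a\in\A$.

\medskip

{\em Step 2. In the neck.} The bounds on $\delta$ and $Y_a$ in \eqref{adm} follow from $y\in Q$. It remains to consider $\vp_J$ on $[0,R]$. In case (A), $G=0$ there. Since $N\le2$, the space $H^1$ embeds into $L^p$ for every $p<\infty$. H\"older's inequality with $p=N/\beta$ gives
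\[
|\K\vp_J|\le CT^{1/4}r^{1-\beta}\le\rho^{3-J\beta}.
\]
In case (B), $G$ is constant on $[0,R]$ and $2-J\beta\le1/2$, so that
\[
|\vp_J|=|u_J(r)-u_J(0)|\le T^{1/4}r^{1/2}\le\rho^{2-J\beta}.
\]
Hence the data are admissible, and Proposition \ref{P1} applies. The first two bounds in \eqref{better} follow from \eqref{Y}, \eqref{small} and \eqref{fix}.

\medskip

{\em Step 3. The top derivative.} Let $v=u_J-G$. Differentiating \eqref{tfe} $J$ times gives
\[
\dot v+\div\left(u^n\grad\laplace v+u^n\grad\laplace G+S\right)=0,\qquad S=\sum_{b=1}^J\binom Jb(u^n)_b\grad\laplace u_{J-b}.
\]
The normal components of $\grad v$ and of the flux vanish on $\partial\Omega$. Testing with $-\laplace v$ and using Young's inequality, we obtain
\begin{equation}\label{energy}
\frac d{dt}\int|\grad v|^2dx\;\le\;\frac12\int u^{-n}\left|u^n\grad\laplace G+S\right|^2dx\;\le\;C+\int u^{-n}|S|^2dx .
\end{equation}
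By Step 1, the last integrand is bounded on $D$. For $r\le R$, \eqref{est1} and the chain rule give $|(u^n)_b|\lesssim\rho^{2n-b\beta}$ for $b<J$, and $|(u^n)_J|\lesssim\rho^{2n-J\beta}+\rho^{2n-2}|u_J|$. Combined with the bound on $P_{J-b}$, this yields $|S|\lesssim\rho^{1-\beta}(\rho^{2-J\beta}+|u_J|)$, and therefore
\[
u^{-n}|S|^2\;\lesssim\;\rho^{d-2-2\beta}\left(\rho^{2(2-J\beta)}+u_J^2\right).
\]
In case (A), $2-J\beta=-\beta$ and $d-2-4\beta>-N$. So the first term has a bounded integral. Also $\rho^{d-2-2\beta}$ is bounded in $L^s$ for some $s>1$, uniformly in $\delta$, while $u_J$ is bounded in every $L^p$ with $p<\infty$. This takes care of the second term. In case (B), we have $|u_J|\le|\eps_J|+|\vp_J|\lesssim\rho^{2-J\beta}$, and by \eqref{J},
\[
d-2-2\beta+2(2-J\beta)>d-2+q=-1 .
\]
In both cases the right-hand side of \eqref{energy} is at most $C$. Now $v(-T)=0$, and $v$ has mean zero by conservation of mass. Poincar\'e's inequality gives $\|v\|_{H^1}\le CT^{1/2}$, which is less than $T^{1/4}/2$ for small $T$.
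\end{proof}

\subsection{Selection of a rupturing solution}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T1} in cases (A) and (B)]
We fix $T<\eta$ as in Propositions \ref{P2} and \ref{P3}.

\medskip

{\em Step 1. The boundary of $Q$ is crossed outwards.} Assume that \eqref{boot} holds up to time $t$. When we differentiate \eqref{y}, the sum telescopes, and we find
\[
\tau\dot y_a=(j-a)y_a+\frac{6(Y_j-\kappa)}{(j-1-a)!}\qquad(0\le a<j).
\]
By \eqref{better}, the last term is at most $1/2$ in modulus. Hence $\pm\dot y_a>0$ if $y_a=\pm1$. Moreover,
\begin{equation}\label{ddelta}
\frac d{dt}\delta^{2-q}=\frac{1-q/2}{\delta^qI}\,Y,
\end{equation}
so that \eqref{c0} and \eqref{inQ} imply
\[
ky_j-\frac3{2c_0}\;\le\;\tau\dot y_j\;\le\;ky_j-\frac{c_0}2 .
\]
Thus $\dot y_j<0$ if $y_j=c_0/(4k)$, and $\dot y_j>0$ if $y_j=2/(kc_0)$.

\medskip

{\em Step 2. Shooting.} For $y\in Q$, let $t_*(y)$ be the supremum of all $t_1\in[-T,0)$ such that the solution starting from $\bar u^y$ exists and satisfies \eqref{boot} on $[-T,t_1]$. Suppose that $t_*(y)<0$ for every $y\in Q$.

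On $[-T,t_*)$ the width $\delta$ is bounded from below. By Propositions \ref{P1} and \ref{P3}, the functions $u$, $1/u$, $\dot u$, $\grad u$ and $\grad\laplace u$ are then bounded, and so the solution extends beyond $t_*$. By \eqref{better}, the last two conditions in \eqref{boot} hold strictly up to a time beyond $t_*$. Therefore $y(t_*)\in\partial Q$. By Step 1, the trajectory lies in the interior of $Q$ before $t_*$ and outside of $Q$ immediately afterwards. Continuous dependence on the initial datum now shows that $t_*$ is continuous on $Q$. Also $t_*=-T$ on $\partial Q$. Hence the map that sends $y$ to the exit point $y(t_*)$ is a continuous retraction of $Q$ onto $\partial Q$, which contradicts Brouwer's theorem.

Consequently, some solution satisfies \eqref{boot} on all of $[-T,0)$. For this solution,
\[
\eps\sim\tau^{2k/(2-q)}=\tau^\alpha,\qquad\tfrac12\rho^2\le u\le\tfrac32\rho^2\ \mbox{ for }r\le R,\qquad u\ge1/C\ \mbox{ on }D .
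\]
It therefore ruptures at $t=0$.

\medskip

{\em Step 3. Asymptotics.} Since $u_J$ is bounded in $H^1$, each $u_a$ with $a<J$ converges in $H^1$ as $t\uparrow0$, and hence pointwise for $r>0$. By \eqref{est1}, $|(\laplace u)'|\le Cr^{\beta-1}$. So $u$ is bounded in $C^{2,\beta}(\bar\Omega)$ and converges in $C^2$. The limit equals $br^2+o(r^2)$ near the origin, with $1/2\le b\le3/2$. Statement (ii) follows from Taylor's formula. By dominated convergence, $\delta^qI$ has a positive limit.

We claim that $Y_j$ converges as well. In case (A), $Y_j=\eps_k$, and the claim follows from $|u_k(t,r)-\eps_k(t)|\le\rho^{\beta/4}$ and the convergence of $u_k(t,r)$ for every $r>0$. In case (B), $W_j$ converges because $u_j$ converges in $C^2(D)$. The integrand of $Z_j$ converges pointwise and is dominated by a multiple of $r^{-1+\beta/4}$, so $Z_j$ converges too. As $Y_a\to0$ for $a<j$, the quotient $Y/\tau^j$ has a limit, which is negative by \eqref{inQ}. Integrating \eqref{ddelta} gives (i).
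\end{proof}

The same proof applies for $N=1$ with the boundary conditions $u(\pm1)=1$, $u''(\pm1)=P$ of \cite{CDGKSZ,CENV}, for any value of the pressure $P$. One takes $f$ equal, near $x=\pm1$, to a quadratic polynomial with these boundary values, so that the compatibility conditions hold. Apart from the local theory, the boundary conditions were used only in Step 3 of the proof of Proposition \ref{P3}. There we now have $v=v''=0$ at $x=\pm1$, which again gives \eqref{energy} and Poincar\'e's inequality. Thus the finite-time alternative in the theorem of \cite{CENV} does occur.

\section*{Appendix: The case $N=1$, $n=3/2$}

Here $d=1$, and the two families of Subsection \ref{S:lin} are in resonance. We look for a solution with $\eps\approx m(t)\tau^k$, where the amplitude $m$ varies slowly. Let $k\ge10$ and
\[
j=k-1,\qquad J=k,\qquad\theta=\frac1{100\,k!},\qquad\beta=\frac{2+\theta}k,\qquad L=|\log\tau| .
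\]
Then $\theta<\beta/200$ and $j\beta<2$. We keep the norm \eqref{norm} and the map \eqref{map}, but drop \eqref{rec} and treat $\eps_1,\dots,\eps_k$ as data. The symbol $o(1)$ refers to $T\to0$ with $R$ fixed. Given $m>0$, we replace \eqref{y} by
\[
e_a=\frac{\eps_a}m-\partial_t^a(\tau^k),\qquad y_a=6\tau^{a-k}\sum_{i=a}^j\frac{e_i\tau^{i-a}}{(i-a)!}\quad(0\le a\le j),\qquad Q=[-1,1]^k .
\]

\begin{proof}[Proof of Theorem \ref{T1} for $N=1$, $n=3/2$]
{\em Step 1. The neck.} Assume that $\tau$ is small and
\begin{equation}\label{A1}
y\in Q,\qquad\|\Phi\|\le1,\qquad\tau^{\theta/4}\le m\le\tau^{-\theta/4}.
\end{equation}
Then $\delta^2\sim m\tau^k$, $|\eps_a|\lesssim\delta^2\tau^{-a}$ for $a\le j$, and $\tau^{-1}\lesssim\delta^{-\beta}\lesssim\tau^{-1-\theta}$. Hence
\begin{equation}\label{A2}
\frac{|u_a|}{\rho^2}+\frac{|\K u_a|}{\rho^3}\;\lesssim\;\frac{\delta^2}{\tau^a\rho^2}+\rho^{-a\beta+\beta/4}\;\lesssim\;\rho^{-a\beta}\qquad(1\le a\le j).
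\end{equation}
For $a<j$, the bound \eqref{est1} on $P_a$ follows, and $\nu_a\ge-1+\beta/2-\theta>-1$. Step 2 of the proof of Proposition \ref{P1} therefore applies: if $|\gamma_a|\le R$ for $a<j$, then the components $(\T\Phi)_a$ with $a<j$ have norm $\lesssim R^{\beta/4}$.

A product of at least two of the quotients in \eqref{A2}, with indices adding up to $a$, is bounded by a multiple of $M_a=\delta^4\tau^{-a}\rho^{-4}+\rho^{-a\beta+\beta/4}$. In particular,
\begin{equation}\label{A3}
\left|P_j+u^{-3/2}\K u_k\right|\;\lesssim\;M_k\;\lesssim\;m\delta^2\rho^{-4}+\rho^{-2+\beta/8}.
\end{equation}

{\em Step 2. Initial data.} For $\tau=T$ and $m=m_0:=1/|\log T|$, each $y\in Q$ determines $\eps_0,\dots,\eps_j$. We take $\eps_k=(-1)^kk!\,m_0$, $\vp_k=0$ and $\gamma_a=0$. By \eqref{A3}, $|\chi_j|\lesssim m_0\rho^{-1}+\rho^{-1+\beta/8}$, and so
\[
|(\T\Phi)_j'|\lesssim m_0|\log\delta|+1\lesssim1 .
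\]
The weight of $\vp_j$ in \eqref{norm} is $\rho^{5\beta/4-\theta}$, and thus $\|\T\Phi\|\lesssim R^{\beta/4}$. The proof of Proposition \ref{P2} now gives a continuous family $\bar u^y$ that realizes these data and has properties (ii) and (iii). In addition, $|\vp_j'(-T)|\lesssim1$ on $[0,R]$.

\medskip

{\em Step 3. The amplitude.} Fix $0\le\vartheta\in C_c^\infty(1,2)$ with integral one. For the solution starting from $\bar u^y$, let $E=\|u_k-G\|_{H^1}$ and
\[
w(t,r)=u_j'-ru_j''=-\int_0^rsP_j\,ds,\qquad\mu(t)=\int w(t,\tau s)\vartheta(s)\,ds .
\]
On $[0,R]$ we have $|u_k-\eps_k|\le Er^{1/2}$. Under \eqref{A1} we have $\tau^{\beta/8}\le m$, and \eqref{A3} yields, for $\tau\le r\le2\tau$,
\[
w=\eps_k\int_0^rs^2u^{-3/2}\,ds+O\left(E\tau^{1/2}+m\right).
\]
Moreover, $\int_0^rs^2\rho^{-3}ds=(k/2-1)L-\frac12\log m+O(1)$. If also $|\vp_0|\lesssim R^{\beta/4}\rho^2$, it follows for small $R$ and $T$ that
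\begin{equation}\label{A4}
\mu=(1+\omega)(k/2-1)L\,\eps_k+O\left(E\tau^{1/2}+m\right),\qquad|\omega|\le\theta .
\end{equation}
At $t=-T$ this shows that $|\mu(-T)|\sim1$. We define $m(t)=\mu(t)/(L\mu(-T))$, so that $m(-T)=m_0$. The bootstrap assumptions are now \eqref{A1} and
\begin{equation}\label{A5}
E\le m(L/\tau)^{1/2}.
\end{equation}

{\em Step 4. Improved bounds.} By \eqref{A1} and \eqref{A5}, $\int E\,dt=o(1)$. Hence $u_a(t)-u_a(-T)$ is $o(1)$ in $L^\infty$ for $a\le j$, and in $H^1$ for $a=j$. As in Step 1 of the proof of Proposition \ref{P3}, we get $u\ge1/C$ on $D$, as well as $\|u_a\|_{C^3(D)}\le C$ and $\gamma_a=o(1)$ for $a<j$. Also $|\vp_j|\lesssim r^{1/2}$. Together with Step 1 and \eqref{fix}, this gives $\|\Phi\|\lesssim R^{\beta/4}$.

Comparing \eqref{A4} at the times $t$ and $-T$, we find
\begin{equation}\label{A6}
\left|\eps_k/m-(-1)^kk!\right|\le3\theta k!+o(1)\le\tfrac1{24}.
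\end{equation}
Next, an integration by parts gives
\[
\dot\mu=\int u_k'(t,\tau s)\left(\vartheta+(s\vartheta)'\right)ds+\tau\int s^2P_j(t,\tau s)\vartheta\,ds .
\]
By \eqref{A3}, \eqref{A5} and \eqref{A6}, we obtain $\tau|\dot\mu|\lesssim E\tau^{1/2}+m\lesssim mL^{1/2}$. Hence
\begin{equation}\label{A7}
\tau|\dot m|\lesssim mL^{-1/2},\qquad\mbox{and so}\qquad|\log m|\lesssim L^{1/2}.
\end{equation}
This improves the last condition in \eqref{A1}.

To improve \eqref{A5}, we use \eqref{energy}. On $D$ we have $|S|\le C(1+E)$. For $r\le R$, we separate the terms of $S$ that contain $u_k$ or $\K u_k$ and get from \eqref{A2} and \eqref{A6} that
\[
|S|\lesssim\rho^3M_{k+1}+\rho\Big(\frac{\delta^2}{\tau\rho^2}+\rho^{-3\beta/4}\Big)\left(m+E\rho^{1/2}\right).
\]
The first bracket is $\lesssim\rho^{-\beta}$. Consequently,
\[
\int_0^Ru^{-3/2}|S|^2dr\;\lesssim\;m^2\tau^{-2}+\delta^{-2\theta-3\beta/2}+m^2\delta^{-3\beta/2}+E^2\;\lesssim\;m^2\tau^{-2},
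\]
where we used $\delta^{-2\theta-3\beta/2}\lesssim\tau^{-7/4}$. By \eqref{A7}, $m^2\tau^{-2}\le2\frac d{dt}(m^2/\tau)$. Integrating \eqref{energy} thus gives $E^2\le Cm^2/\tau$, which improves \eqref{A5} for small $T$.

\medskip

{\em Step 5. Shooting.} By \eqref{A7},
\[
\tau\dot y_a=(k-a)y_a+\frac{6\left(\eps_k/m-(-1)^kk!\right)}{(j-a)!}+O(L^{-1/2})\qquad(0\le a\le j).
\]
In view of \eqref{A6}, the boundary of $Q$ is crossed outwards. The retraction argument of Subsection \ref{S:proof} yields a solution that satisfies \eqref{A1} on $[-T,0)$. By \eqref{A7}, $\eps\sim m\tau^k$ with $\log m/\log\tau\to0$ as $\tau\to0$, which is (i). Since $\dot u$ is bounded and $|(\laplace u)'|\le Cr^{\beta-1}$, statement (ii) follows as before.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB}
{\sc Almgren, R., Bertozzi, A., and Brenner, M.~P.}
Stable and unstable singularities in the unforced Hele-Shaw cell.
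{\em Phys. Fluids 8} (1996), 1356--1370.

\bibitem{BBDP}
{\sc Beretta, E., Bertsch, M., and Dal~Passo, R.}
Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation.
{\em Arch. Rational Mech. Anal. 129} (1995), 175--200.

\bibitem{BernisFriedman}
{\sc Bernis, F., and Friedman, A.}
Higher order nonlinear degenerate parabolic equations.
{\em J. Differential Equations 83} (1990), 179--206.

\bibitem{BertozziSym}
{\sc Bertozzi, A.~L.}
Symmetric singularity formation in lubrication-type equations for interface motion.
{\em SIAM J. Appl. Math. 56} (1996), 681--714.

\bibitem{BertozziNotices}
{\sc Bertozzi, A.~L.}
The mathematics of moving contact lines in thin liquid films.
{\em Notices Amer. Math. Soc. 45} (1998), 689--697.

\bibitem{BBDK}
{\sc Bertozzi, A.~L., Brenner, M.~P., Dupont, T.~F., and Kadanoff, L.~P.}
Singularities and similarities in interface flows.
In {\em Trends and perspectives in applied mathematics}. Springer, New York, 1994, pp.~155--208.

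\bibitem{CarrilloToscani}
{\sc Carrillo, J.~A., and Toscani, G.}
Long-time asymptotics for strong solutions of the thin film equation.
{\em Comm. Math. Phys. 225} (2002), 551--571.

\bibitem{CDGKSZ}
{\sc Constantin, P., Dupont, T.~F., Goldstein, R.~E., Kadanoff, L.~P., Shelley, M.~J., and Zhou, S.-M.}
Droplet breakup in a model of the Hele-Shaw cell.
{\em Phys. Rev. E 47} (1993), 4169--4181.

\bibitem{CENV}
{\sc Constantin, P., Elgindi, T., Nguyen, H., and Vicol, V.}
On singularity formation in a Hele-Shaw model.
{\em Comm. Math. Phys. 363} (2018), 139--171.

\bibitem{CS}
{\sc Coutand, D., and Shkoller, S.}
Well-posedness in smooth function spaces for moving-boundary 1-D compressible Euler equations in physical vacuum.
{\em Comm. Pure Appl. Math. 64} (2011), 328--366.

\bibitem{DGKZ}
{\sc Dupont, T.~F., Goldstein, R.~E., Kadanoff, L.~P., and Zhou, S.-M.}
Finite-time singularity formation in Hele-Shaw systems.
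{\em Phys. Rev. E 47} (1993), 4182--4196.

\bibitem{Eidelman}
{\sc Eidelman, S.~D.}
{\em Parabolic systems}. North-Holland, Amsterdam, 1969.

\bibitem{GiacomelliOtto}
{\sc Giacomelli, L., and Otto, F.}
Rigorous lubrication approximation.
{\em Interfaces Free Bound. 5} (2003), 483--529.

\bibitem{HV}
{\sc Herrero, M.~A., and Vel\'azquez, J.~J.~L.}
Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques.
{\em C. R. Acad. Sci. Paris S\'er. I Math. 319} (1994), 141--145.

\bibitem{MMS}
{\sc Matthes, D., McCann, R.~J., and Savar\'e, G.}
A family of nonlinear fourth order equations of gradient flow type.
{\em Comm. Partial Differential Equations 34} (2009), 1352--1397.

\bibitem{McCannSeis}
{\sc McCann, R.~J., and Seis, C.}
The spectrum of a family of fourth-order nonlinear diffusions near the global attractor.
{\em Comm. Partial Differential Equations 40} (2015), 191--218. arXiv:1311.6525.

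\bibitem{Seis}
{\sc Seis, C.}
The thin-film equation close to self-similarity.
{\em Anal. PDE 11} (2018), 1303--1342.

\bibitem{SeisWinkler}
{\sc Seis, C., and Winkler, D.}
Invariant manifolds for the thin film equation.
{\em Arch. Ration. Mech. Anal. 248} (2024). arXiv:2212.02262.

\bibitem{Solonnikov}
{\sc Solonnikov, V.~A.}
On boundary value problems for linear parabolic systems of differential equations of general form.
{\em Trudy Mat. Inst. Steklov. 83} (1965), 3--163.

\bibitem{Wazewski}
{\sc Wa\.zewski, T.}
Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires.
{\em Ann. Soc. Polon. Math. 20} (1947), 279--313.

\bibitem{Rup}
Finite-time rupture for the thin-film equation for $0<n<1$.
Preprint arXiv:2612.11577 (2026).

\bibitem{Pos}
Positivity of solutions to the thin-film equation for $n\ge\frac{87}{38}$.
Preprint arXiv:2612.22845 (2026).

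\end{thebibliography}
\end{document}
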